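\documentclass[letterpaper,12pt]{article}

\title{Excluded minors for gain graphs over finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{claim}{Claim}[thm]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GF}{GF}

\begin{document}

\maketitle

\begin{abstract}
An elementary lift of a graphic matroid is specified by a biased graph, and the natural way to represent one is to label the edges by elements of a group.
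DeVos, Funk, and Pivotto showed that for every infinite group the biased graphs with such a labeling have infinitely many excluded minors.
We prove that for every finite group there are only finitely many.
This is the analogue of Rota's conjecture for gain graphs.

The main step extends the unique linkage theorem of Robertson and Seymour to gain graphs over an arbitrary finite group.
Our proof does not use the graph minors structure theorem, so it also gives a short proof of the original result.
\end{abstract}

\section{Introduction and preliminaries}

A \emph{biased graph} is a pair $(G,\cB)$, where $G$ is a finite graph and $\cB$ is a set of cycles of $G$, called \emph{balanced}, such that no theta subgraph contains exactly two balanced cycles.
By a theorem of Crapo~\cite{Crapo} and Brylawski~\cite{Brylawski}, these sets $\cB$ correspond to the elementary lifts of the graphic matroid $M(G)$.
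The main examples, due to Zaslavsky~\cite{Zaslavsky}, come from groups.
Given a group $\Gamma$ with identity $\ep$, a \emph{$\Gamma$-gain function} assigns an element of $\Gamma$ to each oriented edge of $G$, with inverse elements on opposite orientations.
The \emph{gain} of a walk is the product of these elements along it.
A gain function \emph{realizes} $(G,\cB)$ if the balanced cycles are exactly those with gain $\ep$, and $(G,\cB)$ is \emph{$\Gamma$-realizable} if some $\Gamma$-gain function realizes it.

A \emph{minor} of a biased graph is obtained by deleting edges and isolated vertices and contracting non-loop edges, where a cycle $C$ of $G/e$ is balanced if $C$ or $C\cup e$ is a balanced cycle of $G$.
The $\Gamma$-realizable biased graphs are closed under minors, and an \emph{excluded minor} is a minor-minimal biased graph outside this class.

Bernstein and Walsh~\cite{BW} studied when a lift has an algebraic origin.
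They found a certificate of non-representability based on lifts, used it to build an infinite antichain of non-representable matroids, and determined the groups whose complete gain graphs have non-elementary lifts.
This leads to a basic question: when a lift does not come from a given group, is there always a certificate of bounded size?
For infinite groups there is not, even for elementary lifts.

\begin{thm}[\cite{DFP}]\label{thm:infinite}
For every infinite group $\Gamma$, the class of $\Gamma$-realizable biased graphs has infinitely many excluded minors.
\end{thm}

Our first main result settles the question for all remaining groups.

\begin{thm}\label{thm:main}
For every finite group $\Gamma$, the class of $\Gamma$-realizable biased graphs has finitely many excluded minors.
\end{thm}

The corresponding statement for matroids over a finite field is Rota's conjecture, for which Geelen, Gerards, and Whittle~\cite{GGWRota} have announced a proof.
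Rota's conjecture implies Theorem~\ref{thm:main} when $\Gamma$ is the additive group of a finite field.
We do not use it, so we obtain the following case independently.

\begin{cor}\label{cor:rota}
For every prime power $q$, only finitely many excluded minors $K$ for $\GF(q)$-representability have an element $e$ for which $K/e$ is graphic.
\end{cor}

To prove Theorem~\ref{thm:main} we need to reroute a cycle without changing its gain.
A \emph{$k$-linkage} in a graph with a gain function is a sequence of $k$ vertex-disjoint oriented paths.
Two linkages are \emph{equivalent} if corresponding paths have the same first vertex, the same last vertex, and the same gain.
A linkage is \emph{tight} if every equivalent linkage contains all vertices of the graph.
The following is our second main result.

\begin{thm}\label{thm:linkage}
For every finite group $\Lambda$ and integer $k\ge1$ there is an integer $w(k,\Lambda)$ such that every graph with a $\Lambda$-gain function and a tight $k$-linkage has tree-width at most $w(k,\Lambda)$.
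\end{thm}

For the trivial group, Theorem~\ref{thm:linkage} gives the unique linkage theorem of Robertson and Seymour~\cite{RS21}, on which their algorithm for disjoint paths rests.
Their proof uses the graph minors structure theorem, and the shorter proof of Kawarabayashi and Wollan~\cite{KW} also works with near-embeddings in surfaces.
Huynh~\cite{Huynh} used structural methods to solve the linkage problem over finite abelian groups.
As far as we know, Theorems~\ref{thm:main} and~\ref{thm:linkage} are new for every non-abelian group.

Our proof of Theorem~\ref{thm:linkage} treats the edges between two paths as a permutation, and shows that they form boundedly many ladders.
For unlabeled $2$-linkages, a precise ladder structure was found by Mayhew, Whittle, and van Zwam~\cite{MWZ}.
From the ladders we obtain a grid whose columns are subpaths of the linkage, and rerouting in this grid is a problem about chord diagrams.

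We now collect our tools.
\emph{Switching} by a map $\eta\colon V(G)\to\Gamma$ replaces the gain $\gamma$ of each edge from $u$ to $v$ by $\eta(u)^{-1}\gamma\,\eta(v)$.
It preserves the cycles of gain $\ep$ and the equivalence of linkages, and any forest can be switched to have gain $\ep$ on all edges.
A \emph{model} of a graph $F$ in $G$ is a family of disjoint connected vertex sets $B_x$ for $x\in V(F)$, called \emph{branch sets}, with an edge between $B_x$ and $B_y$ whenever $xy\in E(F)$.

\begin{thm}[\cite{RS5}]\label{thm:planar}
For every planar graph $F$, every graph of sufficiently large tree-width contains a model of $F$.
\end{thm}

\begin{thm}[\cite{Alon}]\label{thm:pierce}
Consider a finite family of nonempty sets, each a union of at most $d$ intervals of a line.
If no $\nu+1$ of them are pairwise disjoint, then some set of at most $2d^2\nu$ points meets all of them.
\end{thm}

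In a matching between linearly ordered sets $X$ and $Y$, a \emph{cross} is a pair of edges whose orders in $X$ and $Y$ are opposite.
A sequence of crosses is \emph{ordered} if each cross entirely precedes the next in both $X$ and $Y$.
The next result is the gridding theorem for permutations.

\begin{thm}[\cite{HV}]\label{thm:gridding}
For every $a$ there is a $g$ with the following property.
Suppose that a matching between $X$ and $Y$ has no ordered sequence of $a$ crosses, and that the same holds when the order of $Y$ is reversed.
Then $X$ and $Y$ can each be partitioned into at most $g$ intervals so that the matching between any interval of $X$ and any interval of $Y$ is monotone.
\end{thm}

We find the grid in Section~\ref{sec:grid} and prove Theorem~\ref{thm:linkage} in Section~\ref{sec:reroute}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:rota} are proved in Section~\ref{sec:minors}.
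Matroid terminology is as in Oxley~\cite{Oxley}.

\section{Finding a grid}\label{sec:grid}

In this section and the next we fix $k$ and $\Lambda$, and \emph{bounded} means bounded in terms of these.
We write $W_m$ for the wreath product $\Lambda\wr\Sym(m)$.
A system of $m$ disjoint paths from $m$ numbered entrances to $m$ numbered exits determines an element of $W_m$, which records the permutation and the gains.
Concatenating systems multiplies these elements.

Let $\cP$ be a tight $k$-linkage in $G$, and call the edges outside $\cP$ \emph{chords}.
Throughout this section $G$ is simple, each vertex meets at most three chords, and all edges of $\cP$ have been switched to have gain $\ep$.
A \emph{strand} is a subpath of a path of $\cP$, together with one of the two directions of that path.

A \emph{spiral} of length $m\ge1$ is a cyclic sequence of strands $X_1,\dots,X_m$, each with at least two edges, together with a chord from the first vertex of $X_i$ to the last vertex of $X_{i+1}$ for each $i$.
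The strands may overlap.

\begin{lemma}\label{lem:spiral}
Let $S_1,\dots,S_m$ be disjoint strands.
There is no sequence of $|W_m|$ spirals such that
\begin{enumerate}[(a)]
\item each strand of each spiral lies in some $S_i$ and has its direction, and
\item on each $S_i$, the strands of earlier spirals entirely precede those of later spirals.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose there is.
If strands $X_i$ and $X_j$ of one spiral lie in the same $S_l$, and $X_i$ starts no later than $X_j$, let $X$ run from the first vertex of $X_i$ to the last vertex of $X_j$.
Then $X,X_{i+1},\dots,X_{j-1}$ is a shorter spiral, and (a) and (b) still hold.
So we may assume that each spiral has at most one strand in each $S_l$.

To \emph{follow} a spiral, remove the edges and interior vertices of its strands and add its chords.
A path that reaches the first vertex of $X_i$ now continues from the last vertex of $X_{i+1}$.
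Thus each spiral determines an element of $W_m$.
Some nonempty run of consecutive spirals has trivial product.
Following these spirals replaces $S_1,\dots,S_m$ by disjoint paths with the same ends and with gain $\ep$.
The resulting linkage is equivalent to $\cP$ and misses a vertex, a contradiction.
\end{proof}

A \emph{ladder} is a set of disjoint chords between two disjoint strands, its \emph{sides}, whose ends occur in the same order on both sides.
Two strands, one in each side, \emph{agree} along the ladder if both or neither have the direction of their side.

\begin{defn}
A \emph{grid} with $n$ columns and $r$ rows consists of disjoint strands $S_1,\dots,S_n$, the \emph{columns}, and $r$ sets of chords, the \emph{rows}.
Each row has one chord between $S_i$ and $S_{i+1}$ for each $i<n$, and on each column the ends of chords in earlier rows strictly precede those in later rows.
\end{defn}

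It is important that the number $L$ below does not depend on $n$.

\begin{prop}\label{prop:grid}
There is a bounded $L$ such that the following holds for all $n,r\ge2$.
If the tree-width of $G$ is sufficiently large in terms of $k,\Lambda,n,r$, then $G$ has a set of at most $L$ ladders, and a grid with $n$ columns and $r$ rows, such that for each $i<n$ one of the ladders contains all the row chords between $S_i$ and $S_{i+1}$ and has these columns in its sides.
\end{prop}
\begin{proof}
We begin with the ladders.

\begin{claim}
There is a set $Z_0$ of bounded size such that the chords of $G-Z_0$ can be partitioned into a bounded number $L$ of ladders whose sides are components of $\cP-Z_0$.
\end{claim}
\begin{proof}
A chord with both ends on one path forms a spiral of length one with the subpath between its ends.
By Lemma~\ref{lem:spiral}, each path has fewer than $|\Lambda|$ disjoint subpaths of this kind.
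So a set $Z_0$ of bounded size meets all of them, and each chord of $G-Z_0$ joins distinct components of $\cP-Z_0$.

Color the chords with $18$ colors so that distinct chords of the same color have no ends that are equal or adjacent in $\cP$.
The chords of one color between two components form a matching in which every cross gives a spiral of length two.
By Lemma~\ref{lem:spiral} there is no ordered sequence of $|W_2|$ crosses, however the two components are directed.
Theorem~\ref{thm:gridding} now partitions the matching into boundedly many ladders.
\end{proof}

Let $N=(L+1)^n$.
Call a spiral in $G-Z_0$ \emph{coherent} if, for each $i$, the strands $X_i$ and $X_{i+1}$ agree along the ladder containing the chord from $X_i$ to $X_{i+1}$.

\begin{claim}
There is a set $Z\supseteq Z_0$, of size bounded in terms of $k,\Lambda,N$, that meets every coherent spiral of length at most $2N$.
\end{claim}
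\begin{proof}
Lay the components of $\cP-Z_0$ end to end on a line.
By Theorem~\ref{thm:pierce} it suffices to bound the number of disjoint spirals of this kind.
Suppose there are very many, and write $X_i^s$ for the $i$th strand of the $s$th.
We may assume that the length $m$ of the spiral, the ladder of its $i$th chord, and the component and direction of its $i$th strand do not depend on $s$.
Number the spirals so that $X_1^1,X_1^2,\dots$ occur in this order in their common direction.
By coherence the same then holds for $X_2^1,X_2^2,\dots$, and so on for every $i$.

By Ramsey's theorem we may assume that, for $s\ne t$, whether $X_i^s$ is left of $X_j^t$ depends only on $i$, $j$, and whether $s<t$.
Write $i\sim j$ if the answer does depend on whether $s<t$.
In that case the two families interleave: they have the same direction, and in this direction $X_i^s$ and $X_j^s$ both precede $X_i^t$ and $X_j^t$ for $s<t$.
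It follows that $\sim$ is an equivalence relation.
If $i\not\sim j$, then after we discard the first and last spirals, one family lies entirely to the left of the other.
So the classes of $\sim$ occupy at most $m$ disjoint strands, contrary to Lemma~\ref{lem:spiral}.
\end{proof}

Call the components of $\cP-Z$ \emph{segments}.
Let $\cS$ be a set of at most $N$ segments, and let $G[\cS]$ be the subgraph induced by their vertices.
We will remove these vertices one at a time, always from an end of what remains of a segment.
Call a remaining vertex \emph{exposed} if it is among the first two or last two remaining vertices of its segment.

\begin{claim}
As long as vertices remain, some end of a remaining path has no chord to an unexposed remaining vertex.
\end{claim}
\begin{proof}
Suppose not.
There are at most $2N$ strands obtained by directing a remaining path.
For each such strand $S$, choose a chord from its first vertex to an unexposed vertex $b$.
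Let $S'$ be the remaining path that contains $b$, directed to agree with $S$ along the ladder of this chord.
The initial part of $S'$ up to $b$ has at least two edges.
A cycle of the map $S\mapsto S'$ therefore gives a coherent spiral of length at most $2N$ that avoids $Z$, a contradiction.
\end{proof}

Repeatedly remove such an end.
This orders the vertices of $G[\cS]$ as $v_1,v_2,\dots$.
Let $Y_t$ be the set of exposed vertices just before $v_t$ is removed.
It contains $v_t$ and all later neighbors of $v_t$, and a vertex stays exposed until it is removed.
So the sets $Y_t$ form a path-decomposition of $G[\cS]$, and each has size at most $4N$.

Suppose $|\cS|=N$, and consider the connected subgraphs of $G[\cS]$ that meet all $N$ segments.
The \emph{lifetime} of such a subgraph is the interval from the least to the greatest index of its vertices.
It meets $Y_t$ for every $t$ in its lifetime.
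Fix $M$ large in terms of $N,L,r$.
If no $M$ of these subgraphs have pairwise disjoint lifetimes, then fewer than $M$ of the sets $Y_t$ together meet all of them.
If this happens for every $\cS$, delete $Z$ and all these sets from $G$.
Every remaining component meets fewer than $N$ segments, and so has tree-width less than $4N$.
This bounds the tree-width of $G$ in terms of $k,\Lambda,n,r$.

We may therefore assume that some $\cS$ has $M$ such subgraphs with disjoint lifetimes.
The removal process splits each segment into at most two strands, its \emph{halves}, along each of which the indices increase.
Discard the at most $N$ subgraphs that contain an edge of $\cP$ joining two halves.
Each other subgraph $K$ defines a connected graph $J$ whose vertices are the halves that meet $K$.
Two halves are joined in $J$ by an edge labeled $\lambda$ if a chord of $K$ in the ladder $\lambda$ joins them.
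Since $M$ is large, there are subgraphs $K_1,\dots,K_r$, listed in order of lifetime, that define the same labeled graph $J$.

A half $S$ cannot be joined in $J$ to distinct halves $S'$ and $S''$ by edges with the same label $\lambda$.
Indeed, the $\lambda$-chords of $K_1$ at $S$ precede those of $K_2$, so their other ends are similarly separated along the other side of $\lambda$.
This is impossible if each of the disjoint subpaths $S'$ and $S''$ contains ends from both.
Thus every vertex of $J$ has at most $L$ neighbors.
Since $J$ is connected and has at least $N$ vertices, it has a path $S_1,\dots,S_n$.
These halves are the columns, and $K_1,\dots,K_r$ supply the rows.
\end{proof}

\section{Rerouting in a grid}\label{sec:reroute}

Inside a grid we can reconnect the ends of the columns in any planar way.
The following definition records what lies outside.

\begin{defn}
A \emph{diagram} is a finite set of \emph{points} on the $x$-axis, partitioned into pairs.
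At most $k$ pairs are \emph{demands}, and the others are \emph{arcs}.
Each pair has a gain in $\Lambda$, which is inverted when the pair is traversed backward.
A \emph{wire} is a curve in the lower half-plane that joins two points, and it has gain $\ep$.
A \emph{solution} is a set of disjoint wires such that the two points of each demand are joined by a path of wires and arcs whose gain is that of the demand.
The diagram is \emph{tight} if it has a solution, and in every solution these paths contain all points.
\end{defn}

We consider diagrams up to order-preserving isomorphism.
The \emph{span} of an arc or wire is the interval of points from one end to the other.
Let $p=2k|\Lambda|$, and call an arc \emph{short} if fewer than $2p$ points lie strictly between its ends.

\begin{prop}\label{prop:diagram}
For each integer $c$, only finitely many tight diagrams have at most $c$ short arcs.
\end{prop}
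\begin{proof}
Consider such a diagram.
In this proof, bounds may also depend on $c$.

A \emph{cable} consists of $p$ parallel curves running from left to right below the axis, numbered $1,\dots,p$ from the top.
A \emph{move} interrupts the first $j$ curves, for some $j\le p$, at points
\[
a_1<\dots<a_j<b_j<\dots<b_1,
\]
called \emph{ports}: curve $i$ stops at $a_i$ and resumes at $b_i$.
The move may also add \emph{caps}, which are disjoint wires whose spans contain no port.
We require that paths of arcs and caps link $a_1,\dots,a_j$ to $b_1,\dots,b_j$ in some order.
A move therefore acts on the cable by an element of $W_p$.
We identify $\Sym(p)$ with the elements of $W_p$ in which all gains are $\ep$.

A \emph{site} is a set of points containing a distinguished interval, such that the moves whose ports lie in this interval, and whose caps have their spans in the set, generate a subgroup of $W_p$ containing $\Sym(p)$.

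\begin{claim}\label{claim:sites}
The number of pairwise disjoint sites is bounded.
\end{claim}
\begin{proof}
Take a solution, and list the arcs along the path of each demand.
Delete consecutive runs of gain $\ep$ until each list has fewer than $|\Lambda|$ arcs.
Mark the ends of the listed arcs and the points of the demands, so at most $p$ points are marked.
The lists prescribe a pairing of the marked points.
To obtain a solution it suffices to connect these pairs by disjoint paths of gain $\ep$.

Suppose there are many disjoint sites.
Then $|W_p|+1$ of them contain no marked point, offer the same elements of $W_p$ as moves, and have no marked point between their distinguished intervals.
Set one aside and run a cable under the distinguished intervals of the others.
Extend distinct curves of the cable, from its left end, to the marked points.
This can be done without crossings, passing under the cable to reach points on its right.

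Since $W_p$ is finite, each element of $\Sym(p)$ is a product of at most $|W_p|$ of the available moves.
Making at most one move in each site, we permute the curves, with gain $\ep$, so that each pair to be connected is adjacent at the right end of the cable.
We join each pair there and erase the unneeded curves.
The caps create no crossings, since their spans contain no ports or marked points.
This solution avoids the site that we set aside, contrary to tightness.
\end{proof}

\begin{claim}\label{claim:jump}
Take points $u<a_1<\dots<a_p<v$ and $p$ further points to the right of $v$, together with disjoint caps whose spans contain none of these points.
Suppose that paths of arcs and caps link $u$ to $v$, and link $a_1,\dots,a_p$ to the further points.
Then the smallest interval containing all $2p+2$ points, together with the spans of the caps, is a site.
The same holds for the mirror image.
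\end{claim}
\begin{proof}
Let $1\le j<p$.
Let $A$ be the move that sends curve $1$ through $u$, let $B_j$ send curves $1,\dots,j$ through $a_1,\dots,a_j$, and let $C_j$ send curves $1,\dots,j+1$ through $u,a_1,\dots,a_j$.
In $C_j$ the leftmost exit is $v$, so curve $1$ becomes curve $j+1$.
Let $\rho_j\in\Sym(p)$ send $1$ to $j+1$ and send $i+1$ to $i$ for $1\le i\le j$.
Then $C_j$ acts as $A$, followed by $\rho_j$, followed by $B_j$.
So the moves generate every $\rho_j$, and these generate $\Sym(p)$.
Mirroring replaces each move by its inverse.
\end{proof}

We now partition the points into boundedly many intervals, called \emph{zones}, in three steps.

\emph{Step 1.}
Suppose $p$ arcs each have one end inside the span of an arc $\alpha$, and all leave this span on the same side.
By Claim~\ref{claim:jump}, the smallest interval containing these $p+1$ arcs is a site.
By Claim~\ref{claim:sites}, boundedly many points meet all intervals of this kind.
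Make each of these points, and each point of a demand, a zone by itself, and let the remaining intervals be the other zones.

\emph{Step 2.}
Suppose a zone $X$ contains many arcs $\alpha_1,\alpha_2,\dots$ with disjoint spans, listed from left to right.
We may assume that none has another arc inside its span, and then that none is short.
By Step 1, each $\alpha_i$ encloses a point $z_i$ whose arc leads to another zone.
By the Erd\H{o}s--Szekeres theorem, we may pass to a long subsequence in which these arcs lead monotonically to a single zone $Y$.

Join $\alpha_1,\dots,\alpha_p$ end to end by caps, and link $z_1,\dots,z_p$ to $z_{2p},\dots,z_{p+1}$ using nested caps in $Y$.
This gives a site by Claim~\ref{claim:jump}.
Successive groups of $2p$ arcs give disjoint sites, contrary to Claim~\ref{claim:sites}.
Hence we can refine the zones, keeping their number bounded, so that every arc joins distinct zones.

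\emph{Step 3.}
Suppose the arcs between zones $X$ and $Y$ contain a long ordered sequence of crosses, for either order of $Y$.
We may assume that all these crosses have the same ordered pair of gains.
Take $2p$ consecutive crosses and fix $i<p$.
Send curves $i$ and $i+1$ from $X$ to $Y$ along the two arcs of the $i$th cross, and send each other curve $l$ along one arc of the $l$th cross.
Return to $X$ through nested caps in $Y$ and one arc of each of the last $p$ crosses, choosing that arc so that the gains cancel.
This move acts as the transposition $(i,i+1)\in\Sym(p)$.
So successive groups of $2p$ crosses give disjoint sites, again a contradiction.
By Theorem~\ref{thm:gridding}, we can refine the zones so that the arcs between any two zones are monotone.

With these zones fixed, call two consecutive points of a zone a \emph{break} if their arcs lead to different zones.
If there are many breaks, then some zone $X$ has many disjoint breaks that all lead to the same two zones $Y$ and $Y'$.
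Take $2p+2$ consecutive breaks among these.
From the first and the $(p+2)$nd choose the points $u$ and $v$ that lead to $Y'$, and from the others choose the points that lead to $Y$.
One cap in $Y'$ and $p$ nested caps in $Y$ give a site by Claim~\ref{claim:jump}.
By monotonicity, successive groups give disjoint sites.
So the number of breaks is bounded.

It follows that the arcs can be partitioned into boundedly many \emph{bundles}, each of which matches an interval of points monotonically onto a disjoint interval.
The diagram is determined by a word over $\Lambda$ for each bundle, listing its gains, and by its \emph{shape}: the order of these intervals and of the points of the demands, how they are paired, which bundles reverse order, and the gains of the demands.
There are finitely many shapes.

If the proposition is false, then there is an infinite sequence of these diagrams with the same shape and increasing size.
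By Higman's lemma~\cite{Higman}, it has a member $\Delta$ and a later member $\Delta'$ such that each word of $\Delta$ is a subsequence of the corresponding word of $\Delta'$.
Then $\Delta$ is obtained from $\Delta'$ by deleting at least one arc.
A solution of $\Delta$ shows that $\Delta'$ is not tight, a contradiction.
\end{proof}

We now prove Theorem~\ref{thm:linkage}.

\begin{proof}[Proof of Theorem~\ref{thm:linkage}]
Let $\cP$ be a tight $k$-linkage in a graph $G$ of very large tree-width.
By Theorem~\ref{thm:planar}, $G$ has a subgraph of maximum degree three and large tree-width.
Deleting chords preserves tightness, so we may assume the hypotheses of Section~\ref{sec:grid}.

Fix a large $n$ and apply Proposition~\ref{prop:grid} with sufficiently many rows.
Choose $2n+2$ rows whose chords have the same sequence of gains, and discard the first and last of them.
After switching by a constant on each column, all edges of the grid have gain $\ep$.
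Let $s_i$ and $t_i$ be the first and last vertices of $S_i$.
Neither is an end of a row chord.

Define a diagram on the points $s_1<\dots<s_n<t_n<\dots<t_1$.
Its arcs are the subpaths of $\cP$ between successive visits to columns, with their gains.
Each path of $\cP$ that contains a column gives a demand, consisting of its first and last points and the gain between them.
The wires $s_it_i$ form a solution.

We claim that the diagram is tight.
Take any solution and discard the wires that are not on the paths of the demands.
The remaining wires can be realized by disjoint paths in the grid, because a row allows one path to travel across any unoccupied columns.
First join the pairs $s_is_j$, innermost first, using one row each.
Next move the paths for the pairs $s_it_j$ to the leftmost columns, starting with the leftmost path, and then to their destination columns, starting with the rightmost path.
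Finally, join the pairs $t_it_j$, outermost first.
This needs at most $2n$ rows, and uses no point other than the ends of the wires.
Adding the required subpaths of $\cP$ gives a linkage equivalent to $\cP$.
That linkage contains every vertex, so the solution uses every point.

It remains to bound the number of short arcs independently of $n$, since Proposition~\ref{prop:diagram} then bounds $n$.
At most $2p$ short arcs have the form $s_it_j$.
For a short arc $s_is_{i+l}$, record $l\le2p$, the ladders between consecutive members of $S_i,\dots,S_{i+l}$, which sides contain these columns, and their directions.
There are boundedly many possible records.

Suppose that distinct arcs $s_is_{i+l}$ and $s_js_{j+l}$ have the same record, with $S_i$ preceding $S_j$ in their common direction.
Consecutive columns agree along their ladder, because the grid has at least two rows.
So $S_{i+1}$ precedes $S_{j+1}$ in their common direction, and inductively $S_{i+l}$ precedes $S_{j+l}$ in theirs.
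On the other hand, each arc forms a subpath of $\cP$ with its two columns, and these two subpaths are disjoint.
Hence $S_{i+l}$ precedes $S_{j+l}$ in the direction of $S_i$.
But an arc joins the first vertices of $S_i$ and $S_{i+l}$, so their directions are opposite, a contradiction.
The same argument bounds the short arcs $t_it_j$.
\end{proof}

We will use Theorem~\ref{thm:linkage} in the following form.

\begin{cor}\label{cor:avoid}
Let $G$ have a $\Lambda$-gain function and a model of a graph of tree-width greater than $w(k,\Lambda)$.
Then every $k$-linkage in $G$ is equivalent to a linkage that is disjoint from some branch set.
\end{cor}
\begin{proof}
We use induction on $|V(G)|$.
By Theorem~\ref{thm:linkage}, some equivalent linkage $\cP$ misses a vertex $v$.
If $\{v\}$ is a branch set we are done, and if $v$ is in no branch set we delete it and apply induction.
Otherwise, take an edge $e$ from $v$ to another vertex of its branch set, switch at $v$ so that $e$ has gain $\ep$, and contract $e$.
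Both $\cP$ and the model survive.
The linkage given by induction lifts to $G$, using $e$ if necessary, and avoids the same branch set.
\end{proof}

\section{Excluded minors}\label{sec:minors}

Fix a finite group $\Gamma$, and let $(G,\cB)$ be an excluded minor with at least two edges.
Realizations of the blocks of a graph can be combined, so $G$ is connected and has no loop or cut vertex.

We first describe $\cB$ using a larger finite group.
Take an edge $e$, and realizations $\psi_1$ and $\psi_2$ of the deletion and contraction of $e$, both extended by giving $e$ gain $\ep$.
Let $\chi$ be the $\bZ_2$-gain function that is nonzero only on $e$.
Then $\psi=(\psi_1,\psi_2,\chi)$ takes values in $\Lambda_0=\Gamma\times\Gamma\times\bZ_2$.
A cycle avoiding $e$ is balanced exactly when its $\psi_1$-gain is $\ep$, and a cycle containing $e$ is balanced exactly when its $\psi_2$-gain is $\ep$.
So the balance of a cycle is determined by the conjugacy class of its $\psi$-gain.
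The same rule applies after switching $\psi$, deleting edges, and contracting edges of $\psi$-gain $\ep$.

Call a cycle \emph{wrong} for a $\Gamma$-gain function $\phi$ if it is balanced and has gain other than $\ep$, or is unbalanced and has gain $\ep$.
Whether a cycle is wrong depends only on its $(\phi,\psi)$-gain.

The next proof adapts the argument of Geelen and Whittle~\cite{GW} for matroids of bounded branch-width.

\begin{prop}\label{prop:bounded}
For each integer $b$, only finitely many excluded minors have tree-width at most $b$.
\end{prop}
\begin{proof}
For $A\subseteq E(G)$, let $\partial A$ be the set of vertices that meet both $A$ and $E(G)-A$.
The function $|\partial A|$ is symmetric and submodular, and has branch-width at most $b+1$.
By~\cite{GGWLinked} it has a branch-decomposition of that width which is \emph{linked}: for displayed sets $A\subseteq A'$, the minimum of $|\partial X|$ over $A\subseteq X\subseteq A'$ is attained by a set displayed on the path between them.

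If $G$ is large, then the decomposition has a long path.
Along it we find a long chain $A_1\subsetneq\dots\subsetneq A_N$ whose boundaries have the same size $k\le b+1$, with no smaller boundary displayed between them.
By Menger's theorem there are $k$ disjoint paths from $\partial A_1$ to $\partial A_N$ with edges in $A_N-A_1$.
Each meets each $\partial A_i$ exactly once, so they number every $\partial A_i$ by $1,\dots,k$.
Switch $\psi$ to have gain $\ep$ on their edges.

Let $\phi$ be a $\Gamma$-gain function on $A_i$ with no wrong cycle.
For every sequence of at most $k$ internally disjoint, edge-disjoint paths in $A_i$ that meet $\partial A_i$ exactly in their ends, record the numbers of the ends and the $(\phi,\psi)$-gains.
The set of these records is the \emph{profile} of $\phi$.
The number of possible profiles is bounded in terms of $b$ and $\Gamma$.
So there are $i<j$ for which $A_i$ and $A_j$ admit the same profiles.

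Contract the parts of the $k$ paths between $\partial A_i$ and $\partial A_j$, and delete the rest of $A_j-A_i$.
This proper minor has a realization $\phi'$.
Define $\phi$ on $G$ to equal $\phi'$ outside $A_j$, and on $A_j$ to have no wrong cycle and the profile that $\phi'$ has on $A_i$.
For any cycle not contained in $A_j$, we can replace its paths in $A_j$ by paths in $A_i$ with the same record.
This gives a cycle of the minor with the same pair of gains, so the original cycle is not wrong.
Thus $\phi$ realizes $(G,\cB)$, a contradiction.
\end{proof}

To bound the tree-width, we will show that realizations of many different deletions fit together into one gain function.
This uses the following theorem of Neudauer and Slilaty.

\begin{thm}[\cite{NS}]\label{thm:few}
For every finite group $\Gamma$ there is an integer $\nu$ such that every biased graph on a simple $3$-connected graph has at most $\nu$ realizations over $\Gamma$, up to switching.
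\end{thm}

The same bound holds for subdivisions, since only the total gain of a subdivided edge matters up to switching.
We also use a standard consequence of Tutte's decomposition along $2$-separations~\cite{Tutte}.
Suppose a $2$-connected graph $G$ has a model of a simple $3$-connected graph $F$.
Then there is a simple $3$-connected graph $H$ with $V(H)\subseteq V(G)$, the \emph{core}, and a partition of $E(G)$ into \emph{pieces} $Q_h$ for $h\in E(H)$, with these properties:
$Q_h$ contains a path between the ends of $h$;
no other vertex of $Q_h$ lies in $V(H)$ or in another piece;
and the branch sets restrict to a model of $F$ in $H$.

The next lemma finds many places where edges can be deleted independently.

\begin{lemma}\label{lem:remove}
Let $H$ and $F$ be simple $3$-connected graphs with $|V(F)|\ge7$.
Let $(B_x)$ be a model of $F$ in $H$ whose branch sets partition $V(H)$ and each contain a cycle.
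Then each $D_0\subseteq V(F)$ has a subset $D$ with $|D|\ge|D_0|/5$ for which there are pairwise disjoint sets $E_d\subseteq E(H)$ and nonempty sets $R_d\subseteq E_d$, for $d\in D$, with the following properties.
Here $H(I)$ is obtained from $H$ by deleting $\bigcup_{d\in I}R_d$ and all isolated vertices.
\begin{enumerate}[(a)]
\item For each $I\subseteq D$, the graph $H(I)$ is a subdivision of a simple $3$-connected graph, and each subdivided edge of length at least two lies in $E_d$ for some $d\in I$.
\item Some spanning tree $T$ of $H$ meets every $H(I)$ in a spanning tree.
\item Every cycle with an edge in $E_d$ and an edge outside $E_d$ meets $B_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $d\in D_0$ choose an edge $e_d$ in a cycle of $H[B_d]$.
For $I\subseteq D_0$ let $H_I=H-\{e_d:d\in I\}$, and note that the model survives in $H_I$.
Let $U$ be a connected vertex set of $H_I$ whose neighborhood $N(U)$ in $H_I$ has at most two vertices.
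Since $F$ is $3$-connected, $U$ either contains all the branch sets that miss $N(U)$ or meets none of them.
In the latter case call $U$ an \emph{$I$-fragment}.

Since $H$ is $3$-connected, for each $I$-fragment $U$ there is a $d\in I$ with $e_d=xy$, where $x\in U$ and $y\notin U\cup N(U)$.
Then $B_d$ meets $N(U)$, and $U\cup N(U)$ meets at most one other branch set $B_{d'}$.
If it does, call $d'$ a \emph{partner} of $d$.
In that case $N(U)\cap B_d$ is a single vertex $s$, which separates $x$ from $y$ in $H[B_d]-e_d$.
The component of $H[B_d]-e_d-s$ containing $x$ has a neighbor in $B_{d'}$, and none outside $B_d\cup B_{d'}$.
These components are nested as $s$ varies, so $x$ determines $d'$.
Thus $d$ has at most two partners, over all choices of $I$ and $U$.
Choose $D\subseteq D_0$ with $|D|\ge|D_0|/5$ so that no member is a partner of another.

From now on let $I\subseteq D$.
For $U$ and $d$ as above, $U\cup N(U)$ misses $B_{d'}$ for every $d'\in D-\{d\}$.
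So the $I$-fragments are exactly the $\{d\}$-fragments for $d\in I$.
The neighborhood of $U$ in $H$ is $N(U)\cup\{y\}$, so $|N(U)|=2$.
In particular, $H_I$ is $2$-connected.

Let $E_d$ consist of $e_d$ and all edges that meet a $\{d\}$-fragment.
Such a fragment has at most one neighbor in $H$ outside $B_d$, which gives (c).
To see that the sets $E_d$ are disjoint, suppose that a $\{d\}$-fragment $U$ and a $\{d'\}$-fragment $U'$ intersect or are adjacent, where $d\ne d'$.
The connected set $U$ meets $U'\cup N(U')$ and has a vertex in $B_d$ outside it.
So $U$ contains a vertex of $N(U')$, which must lie outside $B_d\cup B_{d'}$.
The same holds with $U$ and $U'$ exchanged.
Hence $U\cup U'$ has at most two neighbors in $H_{\{d,d'\}}$, both in $B_d\cup B_{d'}$, and it meets a third branch set.
It therefore contains all but two branch sets.
But it meets at most four, a contradiction.

The components of $H_I$ outside its core are the maximal $I$-fragments.
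For each $d\in D$, choose a path across each piece of $H_{\{d\}}$, using a single edge when possible.
Let $R_d$ be the set of edges of $H$ on none of these paths, so that $e_d\in R_d\subseteq E_d$.
Fragments for distinct members of $D$ have distinct neighborhoods.
So the pieces of $H_I$ with more than one edge are exactly those of the graphs $H_{\{d\}}$ for $d\in I$.
Thus $H(I)$ is a subdivision of the core of $H_I$, and (a) holds.

For (b), extend a spanning tree of $H(D)$ to a spanning tree $T$ of $H$.
A vertex outside $H(D)$ lies in a $\{d\}$-fragment for some $d$, and all its edges lie in $R_d$.
Fragments for distinct members of $D$ are nonadjacent, so its path to $H(D)$ in $T$ also lies in $R_d$.
If the vertex is in $H(I)$, then $d\notin I$, so this path is in $H(I)$.
\end{proof}

\begin{prop}\label{prop:width}
The excluded minors have tree-width bounded in terms of $\Gamma$.
\end{prop}
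\begin{proof}
Let $\Lambda=\Gamma\times\Lambda_0\times\bZ_2$, and let $F_0$ be a planar graph of tree-width greater than $w(1,\Lambda)$, with $m\ge2$ vertices.
Take a set $D_0$ of points in the plane, large in terms of $\Gamma$ and $m$.
For each $m$-element subset of $D_0$, draw $F_0$ without crossings with those points as its vertices.
Superimpose these drawings in general position and put a vertex at each crossing.
After subdividing and adding edges, we get a simple $3$-connected planar graph $F$ in which any $m$ vertices of $D_0$ are the branch vertices of a subdivision of $F_0$.
Let $F^+$ be a simple $3$-connected planar graph with a model of $F$ in which every branch set contains a cycle.

Suppose $G$ has sufficiently large tree-width.
By Theorem~\ref{thm:planar} it has a model of $F^+$.
Let $H$ be the corresponding core, with pieces $Q_h$.
Then $H$ has a model $(B_x)$ of $F$ with a cycle in each branch set, and we may enlarge the branch sets to partition $V(H)$.
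Take $D$, $E_d$, $R_d$, and $T$ from Lemma~\ref{lem:remove}.
Orient each edge $h$ of $H$, and call a path in $Q_h$ from the tail to the head of $h$ an \emph{$h$-path}.
Fix one $h$-path as the \emph{base path} of $h$.

For each $d\in D$, minimality gives a $\Gamma$-gain function $\phi_d$ on $G$ with no wrong cycle in $\bigcup_{h\notin R_d}Q_h$.
By switching, we may assume that the base paths of the edges of $T$ have gain $\ep$ under every $\phi_d$.

Consider a $\Gamma$-gain function $\phi$ on $Q_h$ with no wrong cycle.
Its \emph{type} consists of the gain of the base path and the set of pairs $(\phi(P),\psi(P))$ over all $h$-paths $P$.
The number of types is at most some $\tau$ depending only on $\Gamma$.
For each piece, fix one function of each type that occurs.
For all $d$ and all $h\notin R_d$, replace $\phi_d$ on $Q_h$ by the fixed function of its type.
This preserves both properties of $\phi_d$, because a cycle through $Q_h$ can be rerouted inside $Q_h$ so that its old pair of gains equals its new one.
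So for each $h$, the functions $\phi_d$ with $h\notin R_d$ have at most $\tau$ different restrictions to $Q_h$.

Say that $d$ and $d'$ \emph{clash} at $h$ if $h\notin R_d\cup R_{d'}$ and some $h$-path has different gains under $\phi_d$ and $\phi_{d'}$.

\begin{claim}
There is an $m$-element set $J\subseteq D$ in which no two members clash.
\end{claim}
\begin{proof}
Suppose not, and let $t>9(\nu|\Gamma|)^2$, with $\nu$ as in Theorem~\ref{thm:few}.
Set $J_0=D$.
Given $J_{i-1}$, choose two of its members that clash, say at $h_i$.
Let $J_i$ be a largest set of members $d$ of $J_{i-1}$ that satisfy $h_i\notin R_d$ and whose functions have the same restriction to $Q_{h_i}$.
One of the two clashing members, say $d_i$, differs from this restriction on some $h_i$-path $P_i$.
Since $|J_i|\ge(|J_{i-1}|-1)/\tau$ and $D$ is large, we can continue for $t$ steps.
The $d_i$ are distinct, the $h_i$ are distinct, $h_i\notin R_{d_i}$, and
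\begin{equation}\label{eq:differ}
\phi_{d_i}(P_i)\ne\phi_{d_j}(P_i)\qquad\text{whenever }i<j.
\end{equation}

Each $h_i$ lies in at most one set $E_d$.
So we can keep at least a third of the indices in such a way that $h_i\notin E_{d_j}$ for distinct kept $i$ and $j$.
Let $I$ be the set of the corresponding $d_i$.
By Lemma~\ref{lem:remove}(a), the kept edges $h_i$ lie in distinct subdivided edges of $H(I)$.
If deleting $x$ edges disconnects a $3$-connected graph, it leaves at most $2x/3$ components.
So we can keep a further third of the indices, forming a set $K$, such that $H(I)-\{h_i:i\in K\}$ is connected.

For $i\in K$ we define two gain functions on $H(I)$.
The function $\alpha_i$ gives each edge the $\phi_{d_i}$-gain of its base path.
The function $\beta_i$ does the same, except that it uses $P_j$ for $h_j$ for every $j\in K$.
The corresponding cycles of $G$ are not wrong for any $\phi_{d_i}$.
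So the $\alpha_i$ all realize one biased graph on $H(I)$, and so do the $\beta_i$.

Fix a vertex of $H(I)$, and allow only switchings that are trivial at this vertex.
By Theorem~\ref{thm:few}, each of the two families has at most $\nu|\Gamma|$ classes under these switchings.
Since $|K|>(\nu|\Gamma|)^2$, there are $i<j$ in $K$ such that $\alpha_i$ is equivalent to $\alpha_j$ and $\beta_i$ is equivalent to $\beta_j$.
Two equivalent functions that agree on a connected spanning subgraph are equal.
The tree $T$ therefore gives $\alpha_i=\alpha_j$.
Then $\beta_i$ and $\beta_j$ agree on $H(I)-\{h_l:l\in K\}$, so $\beta_i=\beta_j$, contrary to~\eqref{eq:differ}.
\end{proof}

Define $\phi$ on each piece $Q_h$ to equal $\phi_d$ for some $d\in J$ with $h\notin R_d$.
No cycle inside a piece is wrong for $\phi$, so every wrong cycle corresponds to a cycle of $H$.
If that cycle of $H$ avoided $R_d$ for some $d\in J$, then the wrong cycle would have the same gain under $\phi$ and $\phi_d$, which is impossible.
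So it meets $R_d$ for every $d\in J$.
By Lemma~\ref{lem:remove}(c), every wrong cycle meets $B_d$ for every $d\in J$.

By the choice of $F$, the graph $G$ has a model of $F_0$ in which each branch set contains $B_d$ for some $d\in J$.
Thus every wrong cycle meets every branch set of this model.
Since $(G,\cB)$ is not $\Gamma$-realizable, there is a wrong cycle $C$.
Choose an edge $f$ of $C$, and let $\chi_f$ be the $\bZ_2$-gain function that is nonzero only on $f$.
Apply Corollary~\ref{cor:avoid} to the path $C-f$ and the $\Lambda$-gain function $(\phi,\psi,\chi_f)$.
We get an equivalent path $P$ that avoids a branch set, and $P$ does not use $f$.
Then $P\cup f$ is a cycle with the same $(\phi,\psi)$-gain as $C$.
It is wrong and avoids a branch set, a contradiction.
\end{proof}

Theorem~\ref{thm:main} follows from Propositions~\ref{prop:bounded} and~\ref{prop:width}.
Some authors also allow the contraction of loops.
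This can only reduce the set of excluded minors, so the theorem holds under that convention as well.

\begin{proof}[Proof of Corollary~\ref{cor:rota}]
Let $K$ be a matroid with a non-loop element $e$ such that $K/e=M(G)$, where $G$ has no isolated vertices.
Let $\cB$ be the set of cycles of $G$ that are circuits of $K$.
Then $(G,\cB)$ is a biased graph, and it determines $K$.
Since graphic matroids are uniquely representable, any $\GF(q)$-representation of $K$ can be put in the form
\[
\begin{pmatrix}1&\phi\\0&A\end{pmatrix},
\]
where the first column represents $e$ and $A$ is an oriented incidence matrix of $G$.
Such a matrix represents $K$ exactly when the row $\phi$ realizes $(G,\cB)$ over the additive group of $\GF(q)$.
Deleting an edge of $G$, or contracting a non-loop edge, corresponds to the same operation in $K$.

An excluded minor $K$ for $\GF(q)$-representability has no loops.
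So if $K/e$ is graphic, then $(G,\cB)$ is an excluded minor for realizability over this additive group, and Theorem~\ref{thm:main} bounds its size.
\end{proof}

We have not extracted a bound on the size of the excluded minors.
Also, Theorem~\ref{thm:main} concerns matroids that come with a specified graph, whereas one frame or lift matroid can arise from many graphs.
We leave open the version in which the graph is not specified; see~\cite{DFP,FMN} for background.

\begin{ques}
Let $\Gamma$ be a finite group.
Do the frame matroids of $\Gamma$-gain graphs have finitely many excluded minors?
Does the same hold for their lift matroids?
\end{ques}

\end{document}
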